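# The exact cost of testing conditional independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants, how many observations are needed to reject conditional independence of $X$ and $Y$ given $Z$ at an arbitrary distribution. Let $p_z$ be the mass of $Z$ at $z$, and let $h(z)$ be the Hellinger distance between the conditional law of $(X,Y)$ and the product of its marginals. The answer is the least $n$ with $\sum_z\min\{np_z,n^2p_z^2\}h(z)^2\ge1$, and a local permutation test attains it. Nothing is assumed about the distribution, and the constants do not depend on the sample spaces. The lower bound rests on a new decomposition of a weakly dependent law into product measures, obtained by stochastic localization. For Lipschitz null hypotheses and finite-valued $X,Y$, we prove an analogous formula for every law of $Z$ in every dimension. Finally, we show that permuting has a polynomial price against classes of alternatives. For a given law of $Z$, if some valid test needs $n$ observations, then a local permutation test needs $O(n^{3/2})$, and this exponent cannot be improved.

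## 1 Introduction

Conditional independence (CI) underlies graphical models, causal inference and variable selection, but it is hard to test. Shah and Peters (2020) showed that for continuous variables no valid test has power at any alternative. When $Z$ has ties, one can permute $Y$ among tied observations and obtain an exact test. Kim, Neykov, Balakrishnan and Wasserman (2022) argued that the real obstacle is a shortage of such collisions, and they extended the local permutation method to continuous $Z$ by binning.

Two basic questions remain. The first is how hard CI is to reject at a given distribution. For two simple hypotheses, the sample complexity is of order $1/H^2$, where $H$ is the Hellinger distance. No counterpart is known for CI. The second is whether anything is lost by calibrating through local permutations, rather than using the best of all valid tests.

This paper answers both questions. At a single alternative, there is an explicit formula and permuting loses only a constant factor. Against a class of alternatives it can lose a power of $n$, and we identify that power for a given law of $Z$.

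### 1.1 Related work

The closest hardness result is Theorem 1 of Kim et al. (2022). It bounds the power of valid tests by a collision probability, and shows that they are powerless when $Z$ is uniform on $M\gg n^4$ values. The bound does not involve the strength of the dependence and has no matching test. Lee and Barber (2021) found a threshold at support size $n^2$ for distribution-free regression. Sutherland (2026) extends the hardness of CI testing to pointwise asymptotic level.

A second line of work computes worst-case rates over all alternatives at a given distance from the null. It includes Canonne et al. (2018), Kim et al. (2023) and Seyfried et al. (2025) for discrete data, and Neykov et al. (2021) under smoothness. These rates are set by the hardest distributions on a given domain and do not determine the cost at a particular one. In this respect our results are closer to the instance-wise theory of goodness-of-fit testing (Valiant and Valiant, 2017; Balakrishnan and Wasserman, 2019).

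Chen, Hore and Barber (2026) study local permutation tests with data-adaptive bins. They show that swapping within pairs is competitive with an oracle likelihood ratio test when the conditional law varies little within pairs. When close pairs are rare, no valid test can reach that benchmark. We compare with the best valid test in every regime.

Our proofs use several existing ideas. Betting on swapped pairs appears in Podkopaev et al. (2023) and Chen et al. (2026). We use ghost samples as in Kim et al. (2022), and random bumps as in Robins et al. (2009). Stochastic localization is due to Eldan (2013), and we use the posterior form of El Alaoui and Montanari (2022). Eldan, Koehler and Zeitouni (2022) use it to cancel a quadratic interaction. The new ingredients are a tilt adapted to the current marginals and a dimension-free bound on replicates.

### 1.2 Our contributions

- **Exact hardness of CI testing (Section 3).** Theorem 1 gives the sample complexity at every distribution, including the dependence on the error probability. A local permutation test is optimal at every distribution.
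- **Weak common causes (Section 3).** Theorem 2 shows that any dependence can be explained by a latent variable that is no easier to detect from two replicates than the dependence itself.
- **Optimality under smoothness (Section 4).** Theorem 3 replaces ties by near-collisions. It holds for every law of $Z$ on a doubling metric space, and the optimal calibration is valid for every binned statistic.
- **The price of permuting (Section 5).** Theorem 4 establishes the sharp exponent $3/2$ for classes of alternatives with a common law of $Z$. It gives the upper bound $2$ for arbitrary classes.

### 1.3 Organization

Section 2 fixes notation, Sections 3–5 state the results, and Section 6 discusses what remains open. Proofs are in Appendix A and auxiliary lemmas in Appendix B.

## 2 Preliminaries

### 2.1 Notation

We observe $n$ i.i.d. copies of $(X,Y,Z)\sim P$, with values in standard Borel spaces. Write $\mu$ for the law of $Z$, $p_z=\mu(\{z\})$, and $P_z$ for the law of $(X,Y)$ given $Z=z$. For a law $R$ of $(X,Y)$, let $R^\perp=R_X\otimes R_Y$, and let $R^k$ be the law of $k$ independent copies. Let $\mathcal P_0$ be the set of all distributions with $X\perp\!\!\!\perp Y\mid Z$.

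For a class $\mathcal A$ of alternatives, $n^*(\mathcal A,\alpha)$ is the least $n$ for which some possibly randomized test has type I error at most $\alpha$ on $\mathcal P_0$ and type II error at most $\alpha$ on $\mathcal A$. We omit $\alpha$ when it equals $1/10$.

### 2.2 Local permutation procedure

The observations are divided into groups according to their $Z$ values. For a statistic $T$, the $p$-value is the fraction of within-group permutations $\pi$ of the $Y$ values for which $T^\pi\ge T$. The test rejects when this fraction is at most the nominal level. The statistic may use auxiliary randomness, which is held fixed across permutations.

Except in Section 4, the groups are the ties in $Z$, so the test is valid on all of $\mathcal P_0$. We define $n_{\rm perm}(\mathcal A,\alpha)$ like $n^*(\mathcal A,\alpha)$, allowing only such tests at nominal level $\alpha$.

### 2.3 Probability metrics

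Let $H^2(P,Q)=\frac12\int(\sqrt{dP}-\sqrt{dQ})^2$. We use the following standard facts.

- $H$ is a metric, and $H^2\le{\rm TV}\le\sqrt2H$.
- $H^2$ is jointly convex and does not increase under Markov kernels.
- The affinity $1-H^2$ is multiplicative over product measures.
- The two errors of any test of $P$ against $Q$ sum to at least $1-{\rm TV}\ge\frac12(1-H^2)^2$.

## 3 Fundamental limits of CI testing

Put $h(z)=H(P_z,P_z^\perp)$ and $\psi(\lambda)=\min\{\lambda,\lambda^2\}$. Define
$$I_n(P)=\sum_z\psi(np_z)\,h(z)^2,$$
where the sum runs over the atoms of $\mu$. Note that $I_n\le n$, and $tI_n\le I_{tn}\le t^2I_n$ for $t\ge1$.

**Theorem 1 (Exact hardness).** *Let $P$, $n\ge1$ and $\alpha\in(0,1)$ be arbitrary.*

*(a) If a test has level $\alpha$ on $\mathcal P_0$ and type II error $\beta$ at $P$, then*
$$1-\beta\le\alpha+32\sqrt{I_n(P)}\qquad\text{and}\qquad\alpha+\beta\ge\tfrac12e^{-8000I_n(P)}-e^{-n/4}.$$

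*(b) Some local permutation test of level $\alpha$ has type II error at most $2\alpha^{-1/2}e^{-I_n(P)/160}$ at $P$.*

**Corollary 1 (Sample complexity).** *Let $N(P,\alpha)=\min\{n:I_n(P)\ge\log(1/\alpha)\}$, with $\min\emptyset=\infty$. There is an absolute constant $C$ such that, for every $P$ and every $\alpha\le1/10$,*
$$C^{-1}N(P,\alpha)-\log(1/\alpha)\le n^*(P,\alpha)\le n_{\rm perm}(P,\alpha)\le C\,N(P,\alpha).$$
*In particular, $n^*(P)\asymp n_{\rm perm}(P)\asymp\min\{n:I_n(P)\ge1\}$ with absolute constants.*

**Remark 1.**

- CI can be rejected at $P$ with non-trivial power exactly when $X$ and $Y$ are dependent on some atom of $Z$. If $Z$ is uniform on $M$ values and $h(z)\equiv h$, the sample complexity is of order $\max\{h^{-2},\sqrt M/h\}$.
- If the conditional marginals were known, the relevant quantity would be $n\,\mathbb Eh(Z)^2$. Not knowing them discounts each observation by $\min\{1,np_Z\}$, which is the order of its chance of being tied.
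- The optimal statistic depends on $P$, as in the Neyman–Pearson lemma, but its validity does not. Averaging the statistics over a finite class gives $n_{\rm perm}(\mathcal A)\le C\log(2|\mathcal A|)\,n^*(\mathcal A)$.

The difficult part is the lower bound at rare values of $Z$. There, $P_z$ must be imitated by a random product measure. The imitation must be essentially exact for one observation, and within $O(h^2)$ for two. A random point mass does the first but not the second.

**Theorem 2 (Weak common cause).** *Let $R$ be any law of $(X,Y)$. For every integer $K$ and every $\zeta>0$, there is a random product probability measure $\Pi$ such that*
$$H^2\big(R^k,\mathbb E\,\Pi^k\big)\le500\,k(k-1)\,H^2(R,R^\perp)+\zeta\qquad\text{for all }k\le K.$$

No density, moment or rank condition is needed. The latent variable is a long sequence of noisy linear observations of $(X,Y)$. Each is chosen to cancel a small part of the remaining dependence, and $\Pi$ is essentially the resulting posterior.

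## 4 Optimality under smoothness conditions

Now let $Z$ take values in a metric space $(\mathcal Z,\mathsf d)$ in which every ball is covered by $D$ balls of half its radius. This includes $\mathbb R^d$ with $\mathsf d=|\cdot|^s$ for $0<s\le1$. Let $X\in[\ell_1]$ and $Y\in[\ell_2]$. As in Kim et al. (2022), let $\mathcal P_0(L)\subset\mathcal P_0$ consist of the laws whose two conditional marginals are $L$-Lipschitz in $z$ for the Hellinger distance.

Write $q_z,r_z$ for the marginals of $P_z$, put $c_z=P_z-q_z\otimes r_z$, and let $\|\cdot\|$ be the Euclidean norm.

**Definition 1 (Regular alternative).** $P$ is *$L$-regular* if $P_z(x,y)\ge\eta$ and $\|c_z\|\le c_0$ for all $x,y,z$, and the maps $q_z$, $r_z$ and $c_z/\|c_z\|^{1/2}$ are $L$-Lipschitz. Here $0/0=0$.

No condition is placed on $\mu$. The analogue of $I_n(P)$ is
$$I_n(P;L)=n\,\mathbb E\Big[h(Z)^2\min\Big\{1,\;n\,\mu\Big(B\big(Z,\sqrt{h(Z)}/L\big)\Big)\Big\}\Big].$$
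With closed balls, the choice $L=\infty$ recovers $I_n(P)$.

**Theorem 3 (Near-collisions).** *There are $c_0,C>0$, depending only on $(\ell_1,\ell_2,\eta,D)$, such that the following holds for every $L$-regular $P$.*

*(a) Every test of level $\alpha$ on $\mathcal P_0(CL)$ has power at most $\alpha+C\sqrt{I_n(P;L)}$ at $P$.*

*(b) Given $\alpha,\beta\in(0,1)$, there is $C'$, depending also on $\alpha$ and $\beta$, with the following property. If $I_n(P;C'L)\ge C'$, there are bins and a rule for pairing observations within bins such that the permutation test on these pairs, at nominal level $\alpha/2$,*

- *has type I error at most $\alpha$ on $\mathcal P_0(L)$ for every statistic that depends on $Z$ only through the bin labels, and*
- *has power at least $1-\beta$ at $P$ for one such statistic.*

**Remark 2.**

- An observation is useful when it has a neighbor within distance of order $\sqrt{h(z)}/L$. The optimal bin width therefore follows the local strength of the dependence. At a given regular alternative, validity for all statistics costs only constants, in the sample size and in $L$.
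- Take $\mu$ uniform on $[0,1]^d$, $\mathsf d=|\cdot|^s$ and $h\asymp\varepsilon$. The threshold is $\varepsilon\asymp\max\{n^{-1/2},n^{-4s/(4s+d)}\}$, the rate of the lower bound of Robins et al. (2009) for the expected conditional covariance. Theorem 3 applies equally to singular, unbounded and mixed discrete–continuous designs.

## 5 The price of permuting

For discrete data, local permutation tests attain the usual worst-case rates (Kim et al., 2022), and by Theorem 1 they are optimal at each single alternative. They are nevertheless not optimal against every class.

**Theorem 4 (Composite alternatives).** *There are absolute constants $c,C>0$ such that:*

*(a) For every class $\mathcal A$, $\;n_{\rm perm}(\mathcal A)\le C\,n^*(\mathcal A)^2$.*

*(b) If the members of $\mathcal A$ share the same law of $Z$, then $n_{\rm perm}(\mathcal A)\le C\,n^*(\mathcal A)^{3/2}$.*

*(c) Let $\mathcal A_M$ consist of the laws with $X\in\{1,2,3\}$, $Y\in\{-1,1\}$, $Z$ uniform on $[M]$, and*
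$$\frac1M\sum_zm_z(1)\,m_z(2)\le-c,\qquad m_z(x)=\mathbb E[Y\mathbf 1\{X=x\}\mid Z=z].$$
*For large $M$, $\;n^*(\mathcal A_M)\asymp M^{1/2}$ and $n_{\rm perm}(\mathcal A_M)\asymp M^{3/4}$.*

**Remark 3.** In $\mathcal A_M$, treatments 1 and 2 tend to push $Y$ in opposite directions, with signs that may change from one stratum to the next. CI implies the inequality $m_z(1)m_z(2)\ge0$, which tied pairs can check. A permutation test can detect only a failure of exchangeability, and in this class that may require four-fold ties.

## 6 Discussion

The difficulty of rejecting CI at a given distribution is determined by one explicit quantity, and local permutations attain it. A polynomial cost of permuting arises only when a single test must cover a large class of alternatives.

**Future directions.**

- **Unknown design.** When the law of $Z$ varies over $\mathcal A$, Theorem 4 places the worst-case exponent in $[3/2,2]$. We do not know its value.
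- **General alternatives under smoothness.** Unlike Theorem 1, Theorem 3 assumes finite alphabets and weak, regular dependence. A formula without these restrictions remains open.

## Appendix A. Proofs of the results in the main text

**Null mixtures.** The *label* of an observation is its value of $Z$ if that value is an atom of $\mu$, and a common symbol $*$ otherwise. Let $\sigma_z$ count the observations with label $z$.

Given independent random product measures $\Pi_z$ at the atoms, we form a random distribution as follows. Labels have the same law as under $P$. On the atom $z$, we draw $(X,Y)$ from $\Pi_z$. On $*$, we draw from the empirical law of $J$ i.i.d. ghost observations from $P(\cdot\mid *)$.

The ghosts have distinct $Z$ values, so this distribution lies in $\mathcal P_0$ almost surely. A valid test therefore keeps its level under the resulting *null mixture*. Under this mixture, $k$ observations labeled $*$ are within $k(k-1)/J$ in total variation of their law under $P$. We always let $J\to\infty$ and omit this term.

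### A.1 Proof of Theorem 1 and Corollary 1

**Part (a).** Fix $m\in\{n,2n\}$ and $\zeta>0$. If $mp_z>1$, call $z$ heavy and set $\Pi_z=P_z^\perp$. Otherwise call $z$ light, and take $\Pi_z$ from Theorem 2 with error $\zeta p_z$. We choose $K_z\ge n$ so large that $\mathbb P\{{\rm Pois}(mp_z)>K_z\}\le\zeta p_z$.

First take $m=n$. Given the labels, both $P^n$ and the null mixture factorize over labels. A heavy atom contributes at most $\sigma_zh(z)^2$ to the squared Hellinger distance. A light atom contributes at most $500\sigma_z(\sigma_z-1)h(z)^2+\zeta p_z$. Averaging over the labels gives $H^2\le500I_n+\zeta$. The first inequality follows from ${\rm TV}\le\sqrt2H$.

Next take $m=2n$ and a sample of size ${\rm Pois}(m)$. The counts are now independent with means $\lambda_z=mp_z$, so affinities multiply over labels. A heavy atom has affinity $e^{-\lambda_zh(z)^2}$. A light atom has affinity $1-a_z$, where $a_z\le500\lambda_z^2h(z)^2+2\zeta p_z$. Moreover $1-a_z\ge\mathbb P(\sigma_z=0)\ge e^{-1}$, and hence $1-a_z\ge e^{-2a_z}$. The total affinity is therefore at least $\exp(-1000I_{2n}-4\zeta)$.

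Apply the test to the first $n$ observations, and accept if there are fewer than $n$. That event has probability at most $e^{-n/4}$. Since $I_{2n}\le4I_n$, letting $\zeta\to0$ gives the second inequality.

**Part (b).** Form $\lfloor\sigma_z/2\rfloor$ disjoint pairs in each atom. Let $T$ be the product over these pairs of the functions $t$ of Lemma 2, taken for $R=P_z$. By Lemma 1, the test rejects whenever $T\ge1/\alpha$. Markov's inequality and Lemmas 2 and 3 give
$$\mathbb P(T<1/\alpha)\le\alpha^{-1/2}\,\mathbb E\exp\Big(-\sum_z\lfloor\sigma_z/2\rfloor\frac{h(z)^2}{12}\Big)\le2\alpha^{-1/2}e^{-I_n/160}.$$

**The corollary.** The upper bound follows from (b) with $n=320N(P,\alpha)$. For the lower bound, apply (a) with $n=\max\{n^*,\lceil4\log(1/\alpha)\rceil\}$. This gives $8000I_n\ge\log\frac1{6\alpha}\ge\frac15\log\frac1\alpha$. Now use $I_{tn}\ge tI_n$. ∎

### A.2 Proof of Theorem 2

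The main work is the following special case.

**Claim.** *Let $Q$ be a finite product measure, and let $R=\rho\,Q$ be a probability measure with $0\le\rho\le2$. Put $D_0=\int(\rho-1)^2dQ$. Then the conclusion of Theorem 2 holds with the bound $32k(k-1)D_0+\zeta$.*

**Step 1. Reduction to finite spaces.** Replace $\rho$ by its conditional expectation on a finite product partition. This preserves the bounds on $\rho$ and does not increase $D_0$. By martingale convergence, it changes $R$ arbitrarily little in total variation. A solution on the cells lifts to the original space by replacing each cell with the normalized restriction of $Q$, and this lifting preserves product measures. So we assume that both spaces are finite.

**Step 2. The localization process.** Fix a horizon $\tau$, a number $\vartheta\in(0,1)$, and a step size $s=\tau/J_0\le1/2$, where $J_0$ is an integer. Define deterministic functions
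$$\rho_0=\rho,\qquad\kappa_j=\rho_j-1,\qquad\rho_{j+1}=\rho_je^{-s\kappa_j}.$$
Then $0\le\rho_j\le2$ and $|\kappa_j|\le1$ for all $j$. Starting from $(R_0,Q_0)=(R,Q)$, we construct random probability measures $R_j$ and random product measures $Q_j$ with $R_j=\rho_jQ_j$.

Given $R_j$, let $q$ and $r$ be its marginal mass functions, each increased pointwise by $\vartheta$. Take a singular value decomposition $\kappa_j(x,y)=\sum_i\omega_ie_i(x)f_i(y)$, with $(e_i)$ orthonormal in $L^2(q)$ and $(f_i)$ orthonormal in $L^2(r)$. For $w=(x,y)$, put
$$u(x)=(\sqrt{\omega_i}\,e_i(x))_i,\qquad v(y)=(\sqrt{\omega_i}\,f_i(y))_i,\qquad g(w)=u(x)+v(y)-\mathbb E_{R_j}[u+v].$$
Then $\langle u(x),v(y)\rangle=\kappa_j(x,y)$. Also, $|g|$ is bounded in terms of $\vartheta$ and the alphabet sizes.

The kernel $\Gamma(w,w')=\langle g(w),g(w')\rangle$ is the double centering of
$$\langle u(x),u(x')\rangle+\langle v(y),v(y')\rangle+\langle u(x),v(y')\rangle+\langle v(y),u(x')\rangle.$$
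Each of these four kernels has squared norm $\sum_i\omega_i^2$ under the weights $q,r$, and these weights dominate the marginals of $R_j$. Centering is an orthogonal projection, so
$$\|\Gamma\|_{L^2(R_j^2)}\le4\|\kappa_j\|_{L^2(q\otimes r)}.\tag{1}$$

Let $\gamma$ be the standard Gaussian measure, and set
$$e_\xi(w)=\exp\big(\sqrt s\,\langle\xi,g(w)\rangle-s|g(w)|^2/2\big),\qquad V(\xi)=\int e_\xi\,dR_j.$$
Draw $\xi$ from the probability measure $V\,d\gamma$, and put
$$R_{j+1}=\frac{e_\xi}{V(\xi)}R_j,\qquad Q_{j+1}=\frac{e_\xi\,e^{s\kappa_j}}{V(\xi)}Q_j.$$
The function $|g|^2-2\kappa_j$ is a function of $x$ plus a function of $y$. Hence $Q_{j+1}$ is again a product measure. Moreover $R_{j+1}=\rho_{j+1}Q_{j+1}$ and $\mathbb E[Q_{j+1}\mid\text{past}]=e^{s\kappa_j}Q_j$.

**Step 3. The dependence decays.** Let $D_j=\int\kappa_j^2\,dQ_j$. Pointwise,
$$\kappa_{j+1}e^{s\kappa_j/2}=\kappa_je^{-s\kappa_j/2}-2\sinh(s\kappa_j/2)=\kappa_j\big(1-s-s\kappa_j/2+O(s^2)\big).$$
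Square this and use $\kappa_j\ge-1$. We obtain $\mathbb ED_{j+1}\le(1-s+O(s^2))\,\mathbb ED_j$, and therefore
$$\mathbb ED_j\le e^{-js+O(\tau s)}D_0.\tag{2}$$

Let $m$ be the total mass of $Q_j$. By Cauchy–Schwarz, $|m-1|\le\|R_j-Q_j\|_1\le\sqrt{mD_j}$. We claim that
$$\int\kappa_j^2\,dR_j^\perp\le8D_j,\qquad{\rm TV}(R_j,Q_j/m)\le\sqrt{2D_j}.\tag{3}$$
If $m\le2$, the first bound holds because $R_j\le2Q_j$ implies $R_j^\perp\le4mQ_j$. The second holds because ${\rm TV}(R_j,Q_j/m)\le\|R_j-Q_j\|_1$. If $m>2$, then $D_j\ge(m-1)^2/m>1/2$ and both bounds are trivial.

Consequently $\|\kappa_j\|_{L^2(q\otimes r)}^2\le8D_j+A\vartheta$, where $A$ depends only on the alphabet sizes.

**Step 4. The law of the replicates moves slowly.** In this step, implied constants may depend on $K$, $\vartheta$ and the alphabet sizes. Given the past, the density of $\mathbb ER_{j+1}^k$ with respect to $R_j^k$ is
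$$F(w_1,\dots,w_k)=\int V(\xi)^{1-k}\prod_{i=1}^ke_\xi(w_i)\,d\gamma(\xi).$$
Since $g$ is centered,
$$V(\xi)=1+\frac s2\int\big(\langle\xi,g\rangle^2-|g|^2\big)dR_j+O\big(s^{3/2}e^{O(|\xi|)}\big),$$
and the middle term has $\gamma$-mean zero. In addition, $\int\prod_ie_\xi(w_i)\,d\gamma=\exp\{s\sum_{i<l}\Gamma(w_i,w_l)\}$. Therefore
$$F=1+s\sum_{i<l}\Gamma(w_i,w_l)+O(s^{3/2}).$$

The summands are orthogonal under $R_j^k$. By (1), the conditional squared Hellinger distance is thus
$$\frac{s^2}8\binom k2\|\Gamma\|^2+O(s^{5/2})\le s^2k(k-1)(8D_j+A\vartheta)+O(s^{5/2}).$$
Joint convexity now gives
$$H\big(\mathbb ER_j^k,\mathbb ER_{j+1}^k\big)\le s\sqrt{k(k-1)(8\mathbb ED_j+A\vartheta)}+O(s^{5/4}).$$
Summing over $j<J_0$ and using (2),
$$\limsup_{s\to0}H\big(R^k,\mathbb ER_{J_0}^k\big)\le2\sqrt{8k(k-1)D_0}+\tau k\sqrt{A\vartheta}.$$

Let $\Pi$ be $Q_{J_0}$ normalized to have mass one. By (2) and (3),
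$$\limsup_{s\to0}{\rm TV}\big(\mathbb ER_{J_0}^k,\mathbb E\Pi^k\big)\le k\sqrt{2D_0e^{-\tau}}.$$
Choose $\tau$ large, then $\vartheta$ small, then $s$ small. This proves the Claim.

**Step 5. General laws.** Write $R=fR^\perp+R_{\rm sing}$ and $h=H(R,R^\perp)$. Then $2h^2=\int(\sqrt f-1)^2dR^\perp+|R_{\rm sing}|$. Put $\rho=\min\{f,2\}$ and $\epsilon=1-\int\rho\,dR^\perp$. The elementary inequalities
$$(f-2)_+\le2(\sqrt f-1)^2,\qquad(\rho-1)^2\le6(\sqrt f-1)^2$$
give $\epsilon\le4h^2$ and $\int(\rho-1)^2dR^\perp\le12h^2$.

Decompose $R=(1-\epsilon)R'+\epsilon R''$, where $R'=\rho R^\perp/(1-\epsilon)$. With probability $1-\epsilon$, draw $\Pi$ from the Claim applied to $R'$ and $Q=R^\perp/(1-\epsilon)$. With probability $\epsilon$, let $\Pi$ be the point mass $\delta_w$ at $w\sim R''$. If $\epsilon=1$, only the second branch is used.

Let $M_k=(1-\epsilon)R'^k+\epsilon\int\delta_w^k\,dR''(w)$. By the Claim and convexity, $H^2(M_k,\mathbb E\Pi^k)\le384k(k-1)h^2$, up to an arbitrarily small error. For $k=1$ we have $M_1=R$. For $k\ge2$, both $M_k$ and $R^k$ dominate $(1-\epsilon)^kR'^k$, so $H^2(R^k,M_k)\le k\epsilon\le4k(k-1)h^2$. The triangle inequality finishes the proof, since $(2+\sqrt{384})^2<500$. ∎

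### A.3 Proof of Theorem 3

Constants $c,C$ depend only on $(\ell_1,\ell_2,\eta,D)$. Put $a(z)=\|c_z\|^{1/2}$. This function is $L$-Lipschitz, and $h(z)\asymp a(z)^2$.

**A covering.** Fix $t\le1/100$ and let $s(z)=ta(z)/L$. Choose a maximal family of points $z_k\in U=\{a>0\}$ with $\mathsf d(z_k,z_l)\ge\min\{s_k,s_l\}$, where $s_k=s(z_k)$. This family is countable, and the balls $B(z_k,s_k)$ cover $U$. Put $B_k=B(z_k,3s_k)$ and $a_k=a(z_k)$.

Since $s(\cdot)$ is $t$-Lipschitz, intersecting balls $B_k,B_l$ have radii within a factor of two. By doubling, each $B_k$ meets at most $C$ others. For $z\in B_k$, regularity gives
$$|a(z)-a_k|,\ \|q_z-q_{z_k}\|,\ \|r_z-r_{z_k}\|\le3ta_k,\qquad\|c_z-c_{z_k}\|\le7ta_k^2.\tag{4}$$

Let $S=\sum_k\psi(n\mu(B_k))a_k^4$. For a small constant $t=t_0$, we have $B_k\subset B(z,\sqrt{h(z)}/L)$ for every $z\in B_k$. For any $t$, we have $B(z,t\sqrt{h(z)}/(CL))\subset B_k$ for every $z\in B(z_k,s_k)$. Integrating and using bounded overlap,
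$$S\le C\,I_n(P;L)\quad\text{when }t=t_0,\qquad I_n(P;CL/t)\le CS\quad\text{for every }t.\tag{5}$$

**Part (a).** Take $t=t_0$, and define
$$\chi_k(z)=\min\{1,(2-\mathsf d(z,z_k)/s_k)_+\},\qquad\varphi_k=\frac{\chi_k}{\max\{1,(\sum_l\chi_l^2)^{1/2}\}}.$$
Each $\varphi_k$ is $C/s_k$-Lipschitz and vanishes outside $B(z_k,2s_k)$, and $\sum_k\varphi_k^2=1$ on $U$.

Let $\Lambda=\{k:n\mu(B_k)\le1\}$. Define $\tilde P$ by the marginal $\mu$ and the conditional laws
$$\tilde P_z=q_z\otimes r_z+c_z\sum_{k\in\Lambda}\varphi_k(z)^2.$$
Their entries are at least $\eta^2$. Hence $H^2(P^n,\tilde P^n)\le C\sum_{k\notin\Lambda}n\mu(B_k)a_k^4\le CS$.

Let $\xi_{kx}$ be independent uniform signs, and let $e_x$ be the standard basis vectors of $\mathbb R^{\ell_1}$. Put
$$u_z=\sum_{k\in\Lambda}\sum_x\xi_{kx}\varphi_k(z)\,a_k\Big(e_x-\frac{\mathbf 1}{\ell_1}\Big),\qquad v_z=\sum_{k\in\Lambda}\sum_x\xi_{kx}\varphi_k(z)\,\frac{c_z(x,\cdot)}{a_k}.$$
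Both vectors have coordinates summing to zero, have norm at most $Ca(z)$, and are $CL$-Lipschitz. For small $c_0$, the conditional laws $(q_z+u_z)\otimes(r_z+v_z)$ therefore define a member of $\mathcal P_0(CL)$ with marginal $\mu$. Since $\sum_xc_z(x,\cdot)=0$, their mean over $\xi$ is $\tilde P_z$.

Let $\Delta_\xi(z)$ be their deviation from this mean, and let $\xi'$ be an independent copy of $\xi$. The $\chi^2$ divergence of the mixture from $\tilde P^n$ satisfies
$$1+\chi^2=\mathbb E(1+W)^n\le\mathbb Ee^{nW},\qquad W=\int\sum_{x,y}\frac{\Delta_\xi\Delta_{\xi'}}{\tilde P_z}\,d\mu(z).$$
The integrand vanishes outside $\bigcup_{k\in\Lambda}B_k$. Partition this union into sets $A_k\subset B_k$, and let $W_k$ be the integral over $A_k$. Then $\mathbb EW_k=0$ and $|W_k|\le C\mu(B_k)a_k^2$.

The variable $W_k$ involves only the signs attached to balls that meet $B_k$. So the $W_k$ split into at most $C$ classes, each consisting of independent variables. Hölder's inequality and Hoeffding's lemma give $\mathbb Ee^{nW}\le e^{CS}$. The mixture is thus within $C\sqrt S$ of $P^n$ in total variation, and (5) proves (a).

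**Part (b).** Split the balls $B_k$ into at most $C$ families of disjoint balls. Use as bins the family that contributes most to $S$. Form disjoint pairs within bins, using only the bin labels, and stop once the sum of $a_k^4$ over the chosen pairs reaches a budget $K$ or no pairs remain. Only the chosen pairs are permuted.

For validity we use Lemma 3 of Kim et al. (2022). It states that if $X\perp\!\!\!\perp Y\mid Z$ and $R_B$ is the law of $(X,Y)$ given $Z\in B$, then
$$H^2(R_B,R_B^\perp)\le C\,\mathbb E\big[H^2(P_{X|Z},P_{X|Z'})\,H^2(P_{Y|Z},P_{Y|Z''})\big].$$
Here $C$ is absolute, and $Z,Z',Z''$ are independent draws from the law of $Z$ given $B$. On $\mathcal P_0(L)$, the right side is at most $Ct^4a_k^4$ for $B=B_k$.

Condition on the bin labels, and replace the law of each paired observation by $R_B^\perp$. The resulting law is invariant under the swaps, and it is within $Ct^2\sqrt{K+1}$ of the true law in total variation. So every binned statistic has type I error at most $\alpha/2+Ct^2\sqrt{K+1}$.

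Under $P$, the matrix $R_{B_k}-R_{B_k}^\perp$ is the average of $c_z$ over $B_k$ plus the cross-covariance of $q_Z$ and $r_Z$ on $B_k$. By (4), its norm is at least $a_k^2/2$. Hence $H^2(R_{B_k},R_{B_k}^\perp)\ge ca_k^4$.

By Lemma 3 of Appendix B, the budget is reached except with probability $2e^{K-cS}$. When it is reached, the product statistic of Lemmas 1 and 2 has conditional type II error at most $(\alpha/2)^{-1/2}e^{-cK}$. Choose $K$ large, then $t$ small, then $C'$ large, and apply (5). ∎

### A.4 Proof of Theorem 4

Let $\phi$ be a test on $n=n^*(\mathcal A)$ observations with both errors at most $1/10$.

**A common reduction.** From a block of observations we will select a data set $\mathcal D$ and an involution that permutes $Y$ values within ties. Both are chosen using only the $Z$ values and auxiliary randomness. Let $\mathcal D'$ be the selected data after the involution, and put $\Delta=\phi(\mathcal D)-\phi(\mathcal D')$. Suppose that $\mathbb E\Delta\ge1/2$ throughout $\mathcal A$.

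The involution changes the sign of $\Delta$. So Lemma 1 applies to the product $T$ of the factors $1+\Delta/8$ over 200 independent blocks. Since $(1+x)^{-1}\le1-x+2x^2$ for $|x|\le1/2$, we get $\mathbb P(T<10)\le10(31/32)^{200}<1/20$. It remains to construct one block.

**Part (a).** Let $\mathcal D$ consist of $n$ observations, with counts $\sigma_z$. Take $10n^2$ further observations as donors, with counts $d_z$. Whenever $\sigma_z\le d_z$, exchange the $Y$ values in $\mathcal D$ at $z$ with those of the first $\sigma_z$ donors at $z$.

Condition on the donors' labels. Form the null mixture with $\Pi_z=P_z^\perp$ if $d_z\ge1$, and with $\Pi_z$ a point mass drawn from $P_z$ if $d_z=0$. Then $\mathcal D'$ can be coupled to agree with a sample from this mixture, unless $\sigma_z\ge\max\{2,d_z+1\}$ for some atom $z$. This exception has probability at most
$$\sum_z\mathbb E[\sigma_z(\sigma_z-1)]\;\mathbb E\frac1{d_z+1}\le\sum_z\frac{n^2p_z^2}{10n^2p_z}\le\frac1{10}.$$
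Hence $\mathbb E\Delta\ge0.7$.

**Part (b).** Put $m=20n$, $b=10\sqrt m$ and $\lambda_z=mp_z$. Take a block of size ${\rm Pois}(bm)$, so that the counts $\sigma_z\sim{\rm Pois}(b\lambda_z)$ are independent. Since $\mu$ is known, we can generate independent $\tau_z\sim{\rm Pois}(\lambda_z)$, each quantile-coupled to $\sigma_z$. Then $\tau_z\le\sigma_z$. By Lemma 4, $2\tau_z\le\sigma_z$ whenever $\tau_z\le b^2\lambda_z/8$.

Keep the first $\tau_z$ observations in each atom, and keep each observation labeled $*$ with probability $1/b$. In random order, these form a ${\rm Pois}(m)$ sample $\mathcal D$ from $P$. We apply $\phi$ to its first $n$ points, and set $\phi=0$ if it has fewer. By Chebyshev's inequality, that event has probability at most $0.06$. Whenever $\tau_z\le b^2\lambda_z/8$, exchange the selected $Y$ values at $z$ with the next $\tau_z$ values at $z$.

Form the null mixture with $\Pi_z=P_z^\perp$ if $b^2\lambda_z\ge8$, and with a random point mass otherwise. Then $\mathcal D'$ can be coupled to agree with a Poisson sample from this mixture, unless some $\tau_z\ge2$ exceeds $b^2\lambda_z/8$. This exception has probability at most
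$$\sum_z\frac{\mathbb E\tau_z(\tau_z-1)}{b^2\lambda_z/8}\le\frac{8m}{b^2}=0.08.$$
Hence $\mathbb E\Delta\ge0.9\cdot0.94-0.1-0.08>1/2$.

With probability at least $0.95$, the 200 blocks fit into $\lceil400bm\rceil=O(n^{3/2})$ observations. If they do not, set $T=1$.

**Part (c): a valid test.** Suppose that $k$ values of $Z$ are tied. From the first two observations at each of them, compute $W=-Y_1Y_2\mathbf 1\{X_1=1,X_2=2\}$. Its conditional mean is $-m_z(1)m_z(2)$, which is nonpositive under CI. By Hoeffding's inequality, rejecting when $\sum W>\sqrt{2k\log10}$ has level $1/10$.

Under $\mathcal A_M$, given $k$, the tied values form a uniformly random subset of $[M]$. So $\sum W$ has mean at least $ck$ and variance at most $k$. With $n=\lceil C\sqrt M\rceil$, the count $k$ converges in law to ${\rm Pois}(C^2/2)$. A large $C$ thus gives power $9/10$.

Theorem 1(a) gives the matching lower bound on $n^*$, because $I_n\le n^2/M$. Part (b) then gives $n_{\rm perm}=O(M^{3/4})$.

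**Part (c): a prior invisible to triples.** Parametrize a law of $(X,Y)$ as $q_x(1+y\theta_x)/2$, so that $m(x)=q_x\theta_x$. Let $\epsilon=1/80$. We mix the following components with the stated weights, and then normalize.

- With weight $1$, take $q=q^0=(\epsilon,\epsilon,1-2\epsilon)$, and take $\theta$ uniform over the six nonconstant sign vectors. Then $\mathbb E\theta_x\theta_{x'}=-1/3$ for $x\ne x'$.
- For each ordered pair $x\ne x'$, take $q_x=4/5$, $q_{x'}=1/5$ and $(\theta_x,\theta_{x'})=\pm(1/2,1)$, with a uniform sign. Its weight is $w_{xx'}=\frac{125}6(2d_{xx'}+d_{x'x})$, where $d_{xx'}=\frac43(q_x^0)^2q_{x'}^0$.

We claim that the law of three conditionally i.i.d. observations is invariant under permuting their $Y$ values. Expand $\mathbb E\prod_{i\le3}q_{x_i}(1+y_i\theta_{x_i})$. Terms of odd degree in $\theta$ vanish by sign symmetry. It therefore suffices that $\mathbb E[q_{x_1}q_{x_2}q_{x_3}\theta_{x_i}\theta_{x_j}]$ be the same for the three pairs $i<j$.

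This is trivial when $x_1=x_2=x_3$. When the three values are distinct, only the first component contributes, and it is symmetric. For a triple $(x,x,x')$, the required identity is, before normalization,
$$\mathbb E[q_x^2q_{x'}\theta_x(\theta_x-\theta_{x'})]=d_{xx'}-\tfrac4{125}w_{xx'}+\tfrac2{125}w_{x'x}=0.$$
It holds by the choice of weights. Invariance for two observations follows by marginalizing.

On the other hand, $w_{12}=w_{21}=\frac{250}3\epsilon^3$. So, before normalization,
$$\mathbb E[m(1)m(2)]=-\frac{\epsilon^2}3+2\cdot\frac{250}3\epsilon^3\cdot\frac2{25}=-\frac{\epsilon^2}6<0.$$
Define $c$ so that the normalized value is $-2c$.

Draw $P_1,\dots,P_M$ independently from this prior. The resulting distribution lies in $\mathcal A_M$ with probability tending to one. Among $N$ observations, a four-fold tie occurs with probability at most $N^4/(24M^3)$. Given $Z$ values with no such tie, the mixture law of the data is invariant under all local permutations. Every local permutation test therefore has average power at most $1/10+N^4/(24M^3)$. Power $9/10$ on $\mathcal A_M$ forces $N\ge M^{3/4}$ for large $M$. ∎

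## Appendix B. Auxiliary lemmas

**Lemma 1 (Products of swaps).** *Let $T=\prod_jt_j$, where the $t_j\ge0$ depend on disjoint blocks of observations. Suppose that block $j$ has a within-group involution $\pi_j$ with $t_j+t_j\circ\pi_j=2$. Then the permutation $p$-value is at most $1/T$.*

*Proof.* The $\pi_j$ generate a subgroup of the local permutations, and $T$ averages to one over each of its cosets. Hence $T$ averages to one over the whole group. Apply Markov's inequality. ∎

**Lemma 2 (One pair).** *Let $\pi$ exchange the $Y$ values of two observations. For every law $R$, there is $t\ge0$ with $t+t\circ\pi=2$ and $\mathbb E_{R^2}\,t^{-1/2}\le\exp\{-H^2(R,R^\perp)/12\}$.*

*Proof.* Let $A=R^2$, let $B$ be its image under $\pi$, and put $M=(A+B)/2$. Take $t=dA/dM$, set equal to $1$ on the $\pi$-invariant null set where $t+t\circ\pi\ne2$. Then $\mathbb E_At^{-1/2}=1-H^2(A,M)$.

The pointwise bound $|\sqrt{(a+b)/2}-\sqrt a|\ge(1-2^{-1/2})|\sqrt a-\sqrt b|$ gives $H^2(A,M)\ge H^2(A,B)/12$. Under $B$ the first observation has law $R^\perp$, so $H(A,B)\ge H(R,R^\perp)$. ∎

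**Lemma 3 (Number of pairs).** *Let $\sigma_z$ be the counts of $n$ i.i.d. draws in disjoint sets of probabilities $p_z$, and let $0\le a_z\le1/12$. Then*
$$\mathbb E\exp\Big(-\sum_za_z\lfloor\sigma_z/2\rfloor\Big)\le2\exp\Big(-\frac1{13}\sum_za_z\psi(np_z)\Big).$$

*Proof.* The left side is nonincreasing in $n$, and $\mathbb P\{{\rm Pois}(n)\le n\}\ge1/2$. It is therefore at most twice its value for independent Poisson counts.

Write $\sigma\sim{\rm Pois}(\lambda)$ as a sum of $r=\lceil\lambda\rceil$ independent ${\rm Pois}(\lambda/r)$ variables. Each is at least $2$ with probability at least $(\lambda/r)^2/6$, and $\lfloor\sigma/2\rfloor$ is at least the number of times this happens. Since $\lambda^2/r\ge\psi(\lambda)/2$,
$$\mathbb Ee^{-a\lfloor\sigma/2\rfloor}\le e^{-(1-e^{-a})\psi(\lambda)/12}\le e^{-a\psi(\lambda)/13}.\qquad∎$$

**Lemma 4 (Poisson comparison).** *If $b\ge2$ and $1\le j\le b^2\lambda/8$, then $\mathbb P\{{\rm Pois}(b\lambda)\ge2j\}\ge\mathbb P\{{\rm Pois}(\lambda)\ge j\}$.*

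*Proof.* Let $G_j$ be a sum of $j$ independent standard exponentials, so that $\mathbb P\{{\rm Pois}(\lambda)\ge j\}=\mathbb P(G_j\le\lambda)$. Since $1+x+\sqrt{2x}\le e^{\sqrt{2x}}$, we have $\mathbb P(G_2>x+\sqrt{2x})\le e^{-x}$. Thus $G_2$ is stochastically smaller than $G_1+\sqrt{2G_1}$.

Summing independent copies and applying Cauchy–Schwarz, $G_{2j}$ is stochastically smaller than $G_j+\sqrt{2jG_j}$. On the event $G_j\le\lambda$, this is at most $\lambda+b\lambda/2\le b\lambda$. ∎
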